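\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[2D Navier-Stokes equations and particles at fixed density]{2D Navier-Stokes Equations are not a hydrodynamic limit of particles at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at fixed density and with any finite viscosity, the mean velocity of a planar particle system does not converge to the solution of the incompressible Navier-Stokes equations, for generic and arbitrarily small initial data. In every dimension we also bound the Reynolds numbers up to which these equations can be derived.
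\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The incompressible Navier-Stokes equations (NSE) are the standard description of a slow viscous flow, and their derivation from the motion of molecules is a part of Hilbert's sixth problem. A formal derivation from Newton's laws at fixed density was given by Esposito and Marra \cite{EM}. It became a theorem for stochastic lattice gases in three dimensions in the works of Esposito, Marra and Yau \cite{EMY} and Quastel and Yau \cite{QY}. Other scalings have given access to the plane as well. Deng, Hani and Ma \cite{DHM} treat hard discs and spheres whose packing fraction tends to zero, and van Meurs, Tsunoda and Xu \cite{MTX} treat a weakly asymmetric lattice gas. For Newtonian particles at fixed density the problem has remained open, see the surveys \cite{BGSS,PS}.

Physicists have long regarded dimension two as exceptional. Alder and Wainwright \cite{AW} found slowly decaying velocity correlations in a gas of hard discs, and the viscosity of a planar fluid of size $L$ is predicted to grow like $\sqrt{\log L}$, see \cite{FNS}. The rigorous results rely on noise in the dynamics. Landim, Ram\'irez and Yau \cite{LRY} proved that the Green-Kubo viscosity of a stochastic lattice gas diverges, and weak coupling limits of the stochastic NSE are studied in \cite{CK,KRYZ}. Closest to our question is an observation in \cite[Section 1]{QY}, recalled in \cite{MTX}: in dimension two the equilibrium fluctuations are not negligible in comparison with the velocity field, so that no deterministic limit is to be expected. This observation concerns the law of large numbers. It does not decide whether the \emph{mean} velocity, which is the quantity described by the one-particle distribution, obeys the NSE. Indeed, for a linear Langevin equation the mean obeys the deterministic equation exactly, however large the fluctuations are. To our knowledge, this question has not been answered for interacting Newtonian particles.

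Here we answer it in the negative, for every interaction and at every density. Consider $N$ particles of unit mass, with positions $Lq_i$ and velocities $v_i$, in a $d$-dimensional periodic box of side $2\pi L$. Let $\rho$ be their density and $\beta$ their inverse temperature. Given a candidate viscosity $\nu>0$, we measure velocities in the unit $U=\nu/L$ and time in the unit $L^2/\nu$. We start from equilibrium and add $Uu_0(q_i)$ to the velocity of the $i$-th particle. The question is whether the expectation of the empirical field
\[
\frac1{NU}\sum_{i=1}^N v_i\,\delta_{q_i}
\]
converges to the solution of
\begin{equation}\label{eq:NS}
\partial_tu+(u\cdot\nabla)u+\nabla\pi=\Delta u,\qquad \nabla\cdot u=0,\qquad u(0)=u_0.
\end{equation}
In these units the size of $u_0$ is the Reynolds number. The size of the thermal fluctuations is governed by
\begin{equation}\label{eq:theta}
\theta:=\frac1{\beta NU^2}=\frac{1}{(2\pi)^d\,\beta\rho\,\nu^2L^{d-2}},
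\end{equation}
which does not depend on $L$ when $d=2$.

We show that in the plane the mean cannot follow \eqref{eq:NS}, even for small data, unless $\theta\to0$. Thus, if a planar fluid of fixed density obeys the NSE in any scaling of this kind, its viscosity must tend to infinity. For bounded $\theta$ the obstruction survives every modification of the initial state that has bounded relative entropy. In any dimension, the equations cannot hold uniformly beyond Reynolds numbers of order $\log(2+1/\theta)$.

The proof compares two Lipschitz constants. As a function of $u_0$, the mean velocity of the particles has a Lipschitz constant at most linear in the Reynolds number. For the NSE this constant is exponentially large. Since both maps are analytic, they differ almost everywhere. The first bound is a Cram\'er-Rao inequality, of the type used for response theory in \cite{DS}. The second is a nonlinear version, for a decaying flow, of the instability found by Meshalkin and Sinai \cite{MS}. We prove it with a combination of energy and enstrophy that is familiar from stability theory, see \cite{Marchioro}. The amplification of molecular fluctuations by instabilities was discussed by Ruelle \cite{Ruelle}, see also \cite{BGME}, and Han-Kwan and Nguyen \cite{HKN} used instabilities to limit the time of validity of mean field limits. Our treatment of general initial states is modelled on Tao's entropy decrement argument \cite{Tao}.

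The paper is organized as follows. Section 2 describes the particle systems and contains the main result, Theorem \ref{thm:main}. In Section 3 we derive estimates for the mean velocity which are independent of the dynamics, and in Section 4 we obtain compactness in a space of entire functions. In Section 5 we construct unstable solutions of \eqref{eq:NS}. Section 6 shows that the two sets of estimates are incompatible, and Section 7 extends this to other initial states. The proof of Theorem \ref{thm:main} is completed in Section 8. Some auxiliary lemmas are collected in the Appendix.

We should also say what is not proved. We do not show that the Green-Kubo integral diverges, nor that a Navier-Stokes limit exists for some diverging viscosity, and we do not obtain the rate $\sqrt{\log L}$. Initial states whose relative entropy tends to infinity are not covered by Section 7.

\section{Statement of the problem and formulation of the main result}

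Throughout, $d\ge2$ and the macroscopic time $T>0$ are fixed.

\begin{notation}\
\begin{enumerate}
\item We put $\T=(\R/2\pi\mathbb Z)^d$ and denote the first two coordinates by $x,y$. The scalar product $\langle\cdot,\cdot\rangle$ and the norm $\|\cdot\|_2$ refer to the Lebesgue measure on $\T$, normalized to total mass one. The supremum norm is denoted by $\|\cdot\|$.
\item $\D$ is the space of smooth, divergence free, real vector fields on $\T$ with mean zero, endowed with the $C^\infty$ topology. Two of its elements play a special role:
\[
f=(2\sin 2y,\,0,\dots,0),\qquad g=(0,\,-\sin x,\,0,\dots,0).
\]
Note that $\|f\|=2$ and $\|g\|=1$.
\item $S_tu_0$ is the smooth solution of \eqref{eq:NS}, and
\[
\Phi(u):=\langle S_Tu,g\rangle .
\]
For $d=2$ this solution is global and unique for every $u_0\in\D$, see \cite{Temam}. For $d\ge3$ we only use data in $\operatorname{span}\{f,g\}$, for which the solution is planar.
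\end{enumerate}
\end{notation}

\begin{assumption}\label{ass}
A \emph{particle system} consists of an integer $N$, positive numbers $L,\beta,\nu$, and the following objects.
\begin{enumerate}
\item A velocity space $V$, which is either $(\R^d)^N$ or its subspace $\{\sum_iv_i=0\}$.
\item An equilibrium measure $\mu$ on $\T^N\times V$. Under $\mu$ the positions $q$ have an arbitrary law. The velocities $v$ are independent of $q$, and are centred Gaussian with covariance $\beta^{-1}\mathrm{Id}_V$.
\item A Markov kernel $P$ on $\T^N\times V$ with $\mu P=\mu$. It represents the evolution over the time $TL^2/\nu$.
\end{enumerate}
We put $U=\nu/L$ and $\rho=N/(2\pi L)^d$, and define $\theta$ by \eqref{eq:theta}.
\end{assumption}

\begin{rem}
The main examples are deterministic. The measure $\mu$ is the canonical Gibbs measure of hard spheres or of a pair potential, and $P$ is given by the Newtonian flow. This flow need only be defined $\mu$-almost everywhere, as it is for hard spheres \cite{Alexander}. Any noise preserving $\mu$ may be added. The second choice of $V$ fixes the total momentum, so our results are not caused by a random drift of the whole system.
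\end{rem}

\begin{defn}[Initial states]
Let $\Pi$ be the orthogonal projection of $(\R^d)^N$ onto $V$. For $u\in\D$ we put
\[
\bar u(q):=\Pi\big(u(q_1),\dots,u(q_N)\big),\qquad \tau_u(q,v):=(q,\,v+U\bar u(q)).
\]
The image of a measure $\lambda$ under $\tau_u$ is denoted by $\tau_u\lambda$. In particular, $\tau_u\mu$ is the local Gibbs state with velocity profile $u$. The relative entropy of a probability measure $\lambda$ with respect to $\mu$ is denoted by $H(\lambda)$.
\end{defn}

Observe that $\tau_u\tau_w=\tau_{u+w}$.

\begin{defn}[Mean velocity]
For $u,\vp\in\D$ and a probability measure $\lambda$ with $H(\lambda)<\infty$, we define
\[
\xi(\vp):=\frac1{NU}\sum_{i=1}^Nv_i\cdot\vp(q_i),\qquad
M^\lambda(u;\vp):=\int P\xi(\vp)\ud(\tau_u\lambda).
\]
We write $M=M^\mu$. For a sequence of particle systems we attach the index $n$ to all these objects.
\end{defn}

\begin{defn}[Navier-Stokes limit]\label{def:limit}
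A sequence of particle systems \emph{has the Navier-Stokes limit at} $u\in\D$ if
\[
\lim_{n\to\infty}M_n(u;\vp)=\langle S_Tu,\vp\rangle\qquad\text{for all }\vp\in\D .
\]
\end{defn}

Only expectations at a single time enter this definition, and no concentration is required.

\begin{problem}\label{prob}
Let $d=2$. Fix the interaction, the density and the temperature, and let $L_n\to\infty$. Is there a viscosity $\nu\in(0,\infty)$ for which the Navier-Stokes limit holds at all $u\in\D$, or at least at all small $u$?
\end{problem}

In Problem \ref{prob} the number $\theta_n$ is a positive constant. Hence part (i) of the following theorem gives a negative answer.

\begin{thm}\label{thm:main}
Under Assumption \ref{ass} the following statements hold.
\begin{enumerate}
\item[(i)] Let $d=2$ and $\limsup_n\theta_n>0$. Then the set of data at which the Navier-Stokes limit holds is nowhere dense in $\D$. It has Lebesgue measure zero in every finite dimensional subspace of $\D$ containing $f$ and $g$.
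\item[(ii)] Let $d=2$, and suppose that the Navier-Stokes limit holds at $Af+Bg$ for all sufficiently small $|A|+|B|$. Then $\beta_n\rho_n\nu_n^2\to\infty$. In particular, $\nu_n\to\infty$ if the density and the temperature are fixed.
\item[(iii)] Let $d\ge2$. There is a constant $C_T$, depending only on $T$, with the following property. For every particle system and every $A\ge C_T\log(2+1/\theta)$ there is $B\in[0,1]$ such that $u=Af+Bg$ satisfies
\begin{equation}\label{eq:barrier}
\big|M(u;g)-\langle S_Tu,g\rangle\big|\ge\frac{e^{-4T}}{2400}\,A .
\end{equation}
\item[(iv)] Let $d\ge2$ and $\Theta\ge1$. There is a finite set $D\subset\operatorname{span}\{f,g\}$, depending only on $T$ and $\Theta$, such that
\begin{equation}\label{eq:general}
\max_{u\in D}\big|M^\lambda(u;g)-\langle S_Tu,g\rangle\big|\ge1
\end{equation}
for every particle system with $\Theta^{-1}\le\theta\le\Theta$ and every $\lambda$ with $H(\lambda)\le\Theta$.
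\end{enumerate}
\end{thm}

\begin{rem}
For hard discs of diameter $\eps$ in a box of unit size and at unit temperature, kinetic theory gives a viscosity of order $(N\eps)^{-1}$. This is the scaling of \cite{DHM}. With this viscosity, $\theta$ is of the order of the packing fraction $N\eps^2$. By (i), the vanishing of the packing fraction is therefore necessary for such a derivation from the canonical local Gibbs state.
\end{rem}

\begin{rem}
The data in (iii) have size between $2A$ and $3A$, so \eqref{eq:barrier} is a relative error which does not decrease as $A$ grows. For $d\ge3$ and fixed $\rho,\beta,\nu$, it appears at Reynolds numbers of order $\log L$. Part (iv) shows that it does not help to reduce the initial fluctuations. For example, $\lambda$ may be $\mu$ conditioned on any event of probability at least $e^{-\Theta}$.
\end{rem}

\section{A priori estimates}

In this section we work with one particle system. For vector fields $u,w$ we put
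\[
(u,w)_q:=\frac1N\,\bar u(q)\cdot\bar w(q).
\]
Since $\Pi$ is an orthogonal projection, $0\le(u,u)_q\le\|u\|^2$ for real $u$. Since $v\in V$, we have $\xi(u)=(NU)^{-1}v\cdot\bar u(q)$. Thus under $\mu$, conditionally on $q$, the variables $\xi(u)$ are centred and jointly Gaussian with covariance $\theta(u,w)_q$. The formula for the shift of a Gaussian measure gives
\begin{equation}\label{eq:density}
Z_u:=\frac{\ud(\tau_u\mu)}{\ud\mu}=\exp\Big(\frac{\xi(u)}\theta-\frac{(u,u)_q}{2\theta}\Big).
\end{equation}

The dynamics will enter only through the function $Y:=P\xi(g)$. We write
\[
F^\lambda(u):=M^\lambda(u;g)=\int Y\ud(\tau_u\lambda),\qquad F(u):=F^\mu(u)=\int YZ_u\ud\mu .
\]
From $\mu P=\mu$, $\|g\|=1$ and the Jensen inequality we get
\begin{equation}\label{eq:Y}
\int Y\ud\mu=0,\qquad\int Y^2\ud\mu\le\theta,\qquad
\int e^{Y^2/4\theta}\ud\mu\le\int e^{\xi(g)^2/4\theta}\ud\mu\le\sqrt2 .
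\end{equation}

\begin{prop}\label{prop:estimates}
Let $H(\lambda)<\infty$, $u,w\in\D$ and $R=\max(\|u\|,\|u+w\|)$. Then
\begin{equation}\label{eq:moment}
\int Y^2\ud\lambda\le4\theta H(\lambda)+2\theta,
\end{equation}
\begin{equation}\label{eq:shift}
\sqrt{H(\tau_u\lambda)}\le\sqrt{H(\lambda)}+\frac{\|u\|}{\sqrt{2\theta}},
\end{equation}
\begin{equation}\label{eq:lip}
|F(u+w)-F(u)|\le\sqrt2\,\Big(1+\frac R{\sqrt\theta}\Big)\|w\| .
\end{equation}
\end{prop}

\begin{proof}[Proof of \eqref{eq:moment}]
Apply the entropy inequality \eqref{eq:entropy} to $Y^2/4\theta$, and use \eqref{eq:Y} together with $\log\sqrt2\le\frac12$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:shift}]
For $a>0$, inequality \eqref{eq:entropy} gives
\[
a\int\xi(u)\ud\lambda\le H(\lambda)+\tfrac12a^2\theta\|u\|^2 .
\]
Optimizing in $a$, we find $\int\xi(u)\ud\lambda\le\|u\|\sqrt{2\theta H(\lambda)}$. Relative entropy is invariant under the bijection $\tau_{-u}$, so $H(\tau_u\lambda)$ equals the entropy of $\lambda$ relative to $\tau_{-u}\mu$. By \eqref{eq:density},
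\[
H(\tau_u\lambda)=H(\lambda)+\int\Big(\frac{\xi(u)}\theta+\frac{(u,u)_q}{2\theta}\Big)\ud\lambda
\le H(\lambda)+\|u\|\sqrt{\frac{2H(\lambda)}\theta}+\frac{\|u\|^2}{2\theta}.
\]
The last expression is the square of the right hand side of \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lip}]
Let $u_a=u+aw$ for $0\le a\le1$, so that $\|u_a\|\le R$. The Gaussian tails of $\xi$ allow us to differentiate under the integral:
\[
\frac{\ud}{\ud a}F(u_a)=\int Y\,\frac{\xi(w)-(u_a,w)_q}{\theta}\ud(\tau_{u_a}\mu).
\]
Under $\tau_{u_a}\mu$, conditionally on $q$, the variable $\xi(w)$ has mean $(u_a,w)_q$ and variance at most $\theta\|w\|^2$. By \eqref{eq:shift} with $\lambda=\mu$ and by \eqref{eq:moment},
\[
\int Y^2\ud(\tau_{u_a}\mu)\le2R^2+2\theta .
\]
The Cauchy-Schwarz inequality bounds the derivative by $\sqrt{2R^2+2\theta}\,\|w\|/\sqrt\theta$, and \eqref{eq:lip} follows.
\end{proof}

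\section{Compactness results}

Let $W\subset\D$ be a finite dimensional subspace and $W_{\mathbb C}$ its complexification. We extend $\xi$ linearly and $(\cdot,\cdot)_q$ bilinearly to $W_{\mathbb C}$. Then \eqref{eq:density} defines $Z_u$, and hence $F(u)$, for complex $u$.

\begin{lem}\label{lem:entire}
The function $F$ is entire on $W_{\mathbb C}$, and
\[
|F(u)|\le\|u\|\exp\Big(\frac{\|u\|^2}{2\theta}\Big),\qquad u\in W_{\mathbb C}.
\]
\end{lem}

\begin{proof}
For fixed $(q,v)$ the map $u\mapsto Z_u$ is entire. If $(w_j)$ is a basis of $W$, then on bounded sets of $u$ we have $|Z_u|\le C\exp(C\sum_j|\xi(w_j)|)$, and this majorant belongs to $L^2(\mu)$. Since $Y\in L^2(\mu)$, the function $F$ is entire.

Write $u=a+ib$ with $a,b\in W$. Integration over the velocities gives $\int Z_u\ud\mu=1$ and
\[
\int|Z_u|^2\ud\mu=\int\exp\Big(\frac{(a,a)_q+(b,b)_q}{\theta}\Big)\ud\mu\le e^{\|u\|^2/\theta}.
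\]
By \eqref{eq:Y} we have $F(u)=\int Y(Z_u-1)\ud\mu$, and therefore
\[
|F(u)|^2\le\theta\big(e^{\|u\|^2/\theta}-1\big)\le\|u\|^2e^{\|u\|^2/\theta}. \qedhere
\]
\end{proof}

The Montel theorem now yields the following result.

\begin{prop}\label{prop:montel}
If $\inf_n\theta_n>0$, then a subsequence of $(F_n)$ converges locally uniformly on $W_{\mathbb C}$ to an entire function.
\end{prop}

\section{Construction of unstable solutions}

We now turn to equation \eqref{eq:NS}. The aim of this section is to produce two data which are exponentially close, but whose solutions are far apart at time $T$.

\begin{prop}\label{prop:unstable}
Let $A>0$ and $\kappa:=Ae^{-4T}\ge10$. Then $\Phi(Af)=0$, and there is a number $B(A)$, depending only on $A$ and $T$, such that
\begin{equation}\label{eq:unstable}
0<B(A)\le\frac{3\kappa}{100}\,e^{-\kappa T/4},\qquad\Phi\big(Af+B(A)g\big)\ge\frac\kappa{600}.
\end{equation}
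\end{prop}

It suffices to consider $d=2$. Write $S_t(Af+Bg)=(-\partial_y\psi,\partial_x\psi)$, where $\psi$ has mean zero. With $J(a,b)=\partial_xa\,\partial_yb-\partial_ya\,\partial_xb$ we have
\begin{equation}\label{eq:stream}
\partial_t\Delta\psi+J(\psi,\Delta\psi)=\Delta^2\psi,\qquad\psi(0)=A\cos2y+B\cos x .
\end{equation}
For $B=0$ the solution is $Ae^{-4t}\cos2y$, which gives $\Phi(Af)=0$. From now on $B>0$.

Both the equation and the datum in \eqref{eq:stream} are invariant under the two maps
\[
\psi(x,y)\mapsto\psi(-x,-y),\qquad\psi(x,y)\mapsto-\psi(\pi-x,\,y+\pi/2).
\]
By uniqueness, so is the solution. Applying the second map twice, we see that $\psi$ is $\pi$-periodic in $y$. Since $\psi$ is also even, the only Fourier modes with $|k|^2\le4$ that can occur are $\cos x$, $\cos2x$ and $\cos2y$. The second map changes the sign of $\cos2x$, so this mode is absent. Hence
\begin{equation}\label{eq:decomp}
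\psi=\alpha(t)\cos2y+\chi,\qquad\chi=p(t)e_1+s(t)e_2+r(t)e_3+\chi',
\end{equation}
where
\[
e_1=\cos x,\qquad e_2=-\sin x\sin2y,\qquad e_3=\cos x\cos4y,
\]
and $\chi'$ is orthogonal to $e_2,e_3$ and contains only modes with $|k|^2\ge5$. The functions $e_1,e_2,e_3$ are eigenfunctions of $-\Delta$ with eigenvalues $1,5,17$ and squared norms $\frac12,\frac14,\frac14$. In this notation
\begin{equation}\label{eq:Phip}
\Phi(Af+Bg)=\langle\nabla\psi(T),\nabla e_1\rangle=\tfrac12\,p(T).
\end{equation}
Finally, we put $\eta:=(\Delta+4)\psi=(\Delta+4)\chi$.

The first lemma shows that $p$ controls the whole perturbation.

\begin{lem}\label{lem:cone}
For all $t\ge0$ we have $p>0$ and
\begin{equation}\label{eq:cone}
\|\eta\|_2^2\le6p^2,\qquad\|\nabla\chi\|_2^2\le2p^2,\qquad|s|\le2p,\qquad13|r|\le3p,
\end{equation}
\begin{equation}\label{eq:alpha}
\alpha^2+p^2\ge A^2e^{-8t}.
\end{equation}
\end{lem}

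\begin{proof}
Let $\psi_k$ be the Fourier coefficients of $\psi$, and define
\[
Q:=4\|\nabla\psi\|_2^2-\|\Delta\psi\|_2^2=\frac32p^2-\sum_{|k|^2\ge5}|k|^2(|k|^2-4)|\psi_k|^2 .
\]
The energy and enstrophy identities are
\[
\frac{\ud}{\ud t}\|\nabla\psi\|_2^2=-2\|\Delta\psi\|_2^2,\qquad
\frac{\ud}{\ud t}\|\Delta\psi\|_2^2=-2\|\nabla\Delta\psi\|_2^2 .
\]
They give
\[
Q'=-3p^2+2\sum_{|k|^2\ge5}|k|^4(|k|^2-4)|\psi_k|^2\ge-2Q .
\]
Since $Q(0)=\frac32B^2>0$, we have $Q>0$ at all times. Thus $p$ never vanishes, so it stays positive, and
\begin{equation}\label{eq:tail}
\sum_{|k|^2\ge5}|k|^2(|k|^2-4)|\psi_k|^2\le\frac32p^2 .
\end{equation}
Consequently $\|\eta\|_2^2\le\frac92p^2+\frac32p^2$ and $\|\nabla\chi\|_2^2\le\frac12p^2+\frac32p^2$. Keeping only the contribution of $e_2$, or of $e_3$, in \eqref{eq:tail}, we obtain $s^2\le\frac65p^2$ and $r^2\le\frac6{221}p^2$. This proves \eqref{eq:cone}.

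Because $Q>0$, the energy identity implies $\frac{\ud}{\ud t}\|\nabla\psi\|_2^2\ge-8\|\nabla\psi\|_2^2$. Therefore
\[
2\alpha^2+2p^2\ge2\alpha^2+\|\nabla\chi\|_2^2=\|\nabla\psi\|_2^2\ge2A^2e^{-8t},
\]
which is \eqref{eq:alpha}.
\end{proof}

Next we derive the equations for $p$ and $s$.

\begin{lem}\label{lem:ode}
For all $t\ge0$,
\begin{equation}\label{eq:ode}
\big|p'+p-\alpha s\big|\le7p^2,\qquad
\Big|s'+5s-\frac\alpha5(6p+13r)\Big|\le7p^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $-\Delta e=\ell e$ with $\ell>0$. We test \eqref{eq:stream} with $e$. Since $J(\psi,\Delta\psi)=J(\psi,\eta)$ and $\langle J(\psi,\eta),e\rangle=\langle\eta,J(e,\psi)\rangle$, we get
\begin{equation}\label{eq:test}
\frac{\ud}{\ud t}\langle\psi,e\rangle=-\ell\langle\psi,e\rangle+\frac\alpha\ell\langle\eta,J(e,\cos2y)\rangle+\frac1\ell\langle\eta,J(e,\chi)\rangle .
\end{equation}
By \eqref{eq:cone},
\[
|\langle\eta,J(e,\chi)\rangle|\le\|\nabla e\|\,\|\eta\|_2\|\nabla\chi\|_2\le\sqrt{12}\,\|\nabla e\|\,p^2 .
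\]
A direct computation gives
\[
J(e_1,\cos2y)=-2e_2,\qquad J(e_2,\cos2y)=e_1-e_3 .
\]
The coefficients of $\eta$ along $e_1,e_2,e_3$ are $3p$, $-s$, $-13r$. Hence
\[
\langle\eta,J(e_1,\cos2y)\rangle=\frac s2,\qquad\langle\eta,J(e_2,\cos2y)\rangle=\frac{6p+13r}4 .
\]
Now use \eqref{eq:test} with $e=e_1$, for which $\langle\psi,e_1\rangle=p/2$ and $\|\nabla e_1\|=1$, and with $e=e_2$, for which $\langle\psi,e_2\rangle=s/4$ and $\|\nabla e_2\|\le2$. The two remainders are at most $2\sqrt{12}\,p^2$ and $\frac85\sqrt{12}\,p^2$, and both constants are smaller than $7$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unstable}]
By Lemma \ref{lem:analytic}, the function $B\mapsto\max_{[0,T]}p$ is continuous. It vanishes at $B=0$, and it is at least $B$ because $p(0)=B$. We can therefore choose $B=B(A)\in(0,\kappa/100]$ such that
\begin{equation}\label{eq:max}
\max_{0\le t\le T}p(t)=\frac\kappa{100}.
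\end{equation}
By \eqref{eq:alpha} we have $\alpha^2\ge\kappa^2-p^2$ on $[0,T]$. As $\alpha$ is continuous and $\alpha(0)>0$, it follows that $\alpha\ge\frac56\kappa$ there. By \eqref{eq:cone}, $6p+13r\ge3p$. So the second estimate in \eqref{eq:ode} yields
\[
s'\ge-5s+\frac\kappa2p-\frac{7\kappa}{100}p=-5s+\frac{43\kappa}{100}p .
\]
Since $s(0)=0$, this implies $s\ge0$ on $[0,T]$. The first estimate in \eqref{eq:ode} then gives
\[
p'\ge-p+\frac{5\kappa}6s-\frac{7\kappa}{100}p .
\]
Adding the two inequalities and using $\kappa\ge10$, we obtain
\[
(p+s)'\ge\Big(\frac{36\kappa}{100}-1\Big)p+\Big(\frac{5\kappa}6-5\Big)s\ge\frac\kappa4(p+s).
\]
Recall that $p\le p+s\le3p$. Hence
\[
Be^{\kappa T/4}\le p(T)+s(T)\le\frac{3\kappa}{100}.
\]
Moreover $p+s$ is increasing, so \eqref{eq:max} shows that $3p(T)\ge p(T)+s(T)\ge\kappa/100$. In view of \eqref{eq:Phip}, both parts of \eqref{eq:unstable} follow.
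\end{proof}

\section{The non-existence of the hydrodynamic limit}

We compare $F$ with $\Phi$ in two steps. In Step 1 we find a discrepancy at large Reynolds number. In Step 2 we use analyticity to spread it to almost all data.

\subsection{Step 1}

\begin{lem}\label{lem:barrier}
There is a constant $C_T$ such that, for every particle system and every $A\ge C_T\log(2+1/\theta)$, we have $\kappa=Ae^{-4T}\ge10$, $B(A)\le1$ and
\[
\max_{B\in\{0,B(A)\}}\big|F(Af+Bg)-\Phi(Af+Bg)\big|\ge\frac\kappa{2400}.
\]
\end{lem}

\begin{proof}
Since $\log(2+1/\theta)\ge\log2$, a large $C_T$ guarantees $\kappa\ge10$ and, by \eqref{eq:unstable}, also $B(A)\le1$. We have
\[
1+\frac{3A}{\sqrt\theta}\le(1+3A)\Big(2+\frac1\theta\Big)^{1/2},\qquad\frac{\kappa T}4=\frac{Te^{-4T}}4\,A .
\]
After increasing $C_T$ we may therefore assume that
\begin{equation}\label{eq:large}
36\sqrt2\,\Big(1+\frac{3A}{\sqrt\theta}\Big)\le e^{\kappa T/4}.
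\end{equation}
The data $Af$ and $Af+B(A)g$ have norm at most $3A$. By \eqref{eq:lip}, \eqref{eq:unstable} and \eqref{eq:large},
\[
\big|F(Af+B(A)g)-F(Af)\big|\le\sqrt2\,\Big(1+\frac{3A}{\sqrt\theta}\Big)\frac{3\kappa}{100}e^{-\kappa T/4}\le\frac\kappa{1200}.
\]
The corresponding increment of $\Phi$ is at least $\kappa/600$. So the absolute values of the two errors add up to at least $\kappa/1200$.
\end{proof}

\subsection{Step 2}

\begin{lem}\label{lem:null}
Let $d=2$ and $\theta_0:=\inf_n\theta_n>0$, and put
\[
\mathcal G:=\{u\in\D:\ F_n(u)\to\Phi(u)\}.
\]
Then $\mathcal G\cap W$ is Lebesgue null in every finite dimensional subspace $W\subset\D$ containing $f$ and $g$. Moreover, $\mathcal G$ is nowhere dense in $\D$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:montel}, a subsequence of $(F_n)$ converges on $W$ to the restriction $F_\infty$ of an entire function. By Lemma \ref{lem:analytic}, the function $F_\infty-\Phi$ is real analytic on $W$. It vanishes on $\mathcal G\cap W$.

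Fix $A\ge C_T\log(2+1/\theta_0)$. Lemma \ref{lem:barrier} applies to every $n$ with the same two data $Af$ and $Af+B(A)g$. Passing to the limit, we see that $F_\infty-\Phi$ is not identically zero. The zero set of a nontrivial real analytic function on $W$ is Lebesgue null, and the first claim follows.

By \eqref{eq:lip}, the functions $F_n$ are Lipschitz on balls of the supremum norm, uniformly in $n$. Since $\Phi$ is continuous on $\D$, the set $\mathcal G$ is closed. If it contained a neighbourhood of some $u_0\in\D$, it would contain a nonempty open subset of $\operatorname{span}\{f,g,u_0\}$. This contradicts the first claim.
\end{proof}

\section{Some further classes of initial states}

For a general $\lambda$ the estimate \eqref{eq:lip} is not available, because $\lambda$ may change substantially under a very small shift. However, a bound on the entropy prevents this from happening at many different scales, whereas Proposition \ref{prop:unstable} provides infinitely many scales.

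\begin{lem}\label{lem:general}
For every $\Theta\ge1$ there is a finite set $D\subset\operatorname{span}\{f,g\}$, depending only on $T$ and $\Theta$, such that
\[
\max_{u\in D}|F^\lambda(u)-\Phi(u)|\ge1
\]
whenever $\Theta^{-1}\le\theta\le\Theta$ and $H(\lambda)\le\Theta$.
\end{lem}

\begin{proof}
Below, $K$ denotes constants depending only on $\Theta$. We abbreviate $\Phi(Af+Bg)$ to $\Phi(A,B)$, and similarly for $F^\lambda$. The integer $m$ will be fixed at the end of the proof.

Firstly, we choose the data. We select $A_1,\dots,A_m$ one after another, and write $\kappa_j=A_je^{-4T}$ and $B_j=B(A_j)$. Once $A_j$ is selected, the continuity of $\Phi$ gives $\eps_j>0$ such that
\begin{equation}\label{eq:cont}
|\Phi(A_j,c+b)-\Phi(A_j,c)|\le\frac{\kappa_j}{4800}\qquad\text{for }c\in\{0,B_j\},\ 0\le b\le\eps_j .
\end{equation}
Since $B(A)\to0$ as $A\to\infty$, we can take $A_j$ so large that
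\[
\kappa_j\ge4800,\qquad B_j\le2^{-j}\min(1,\eps_1,\dots,\eps_{j-1}).
\]
For $0\le j\le m$, let $\mathrm{Av}_j$ denote the average over the numbers $b=\sum_{i>j}\sigma_iB_i$, where the $\sigma_i\in\{0,1\}$ are chosen independently and uniformly. These numbers lie in $[0,1]$, and for $j\ge1$ they are at most $\eps_j$. We put
\[
D:=\Big\{A_jf+\Big(\sum_{i=1}^m\sigma_iB_i\Big)g:\ 1\le j\le m,\ \sigma\in\{0,1\}^m\Big\}.
\]
By \eqref{eq:unstable} and \eqref{eq:cont}, for every $1\le j\le m$,
\begin{equation}\label{eq:jump}
\mathrm{Av}_j\big[\Phi(A_j,B_j+b)-\Phi(A_j,b)\big]\ge\frac{\kappa_j}{600}-\frac{2\kappa_j}{4800}=\frac{6\kappa_j}{4800}.
\end{equation}

Secondly, we find a good scale. Define $\lambda_j:=\mathrm{Av}_j[\tau_{bg}\lambda]$. Then
\[
\lambda_m=\lambda,\qquad\lambda_{j-1}=\tfrac12\big(\lambda_j+\tau_{B_jg}\lambda_j\big).
\]
By \eqref{eq:shift} and the convexity of $H$, we have $H(\lambda_j)\le K$. Another application of \eqref{eq:shift} gives $H(\tau_{B_jg}\lambda_j)\le H(\lambda_j)+KB_j$. Let $I_j$ be the Jensen-Shannon divergence of $\lambda_j$ and $\tau_{B_jg}\lambda_j$. By \eqref{eq:JS1},
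\[
I_j=\tfrac12H(\lambda_j)+\tfrac12H(\tau_{B_jg}\lambda_j)-H(\lambda_{j-1})\le H(\lambda_j)-H(\lambda_{j-1})+KB_j .
\]
Summation gives $\sum_{j=1}^mI_j\le K$. Hence $I_j\le K/m$ for some $j$, which we now fix.

Finally, we apply the bijection $\tau_{A_jf}$ to the two measures $\lambda_j$ and $\tau_{B_jg}\lambda_j$. This does not change their divergence. Their midpoint becomes $\tau_{A_jf}\lambda_{j-1}$, and by \eqref{eq:shift} and \eqref{eq:moment},
\[
\int Y^2\ud(\tau_{A_jf}\lambda_{j-1})\le KA_j^2 .
\]
So \eqref{eq:JS2} yields
\[
\Big|\mathrm{Av}_j\big[F^\lambda(A_j,B_j+b)-F^\lambda(A_j,b)\big]\Big|\le\frac{KA_j}{\sqrt m}=\frac{Ke^{4T}}{\sqrt m}\,\kappa_j .
\]
The constant $K$ depends neither on $m$ nor on the $A_j$. We fix $m$ so that $Ke^{4T}/\sqrt m\le1/4800$. A comparison with \eqref{eq:jump} gives
\[
2\max_{u\in D}|F^\lambda(u)-\Phi(u)|\ge\frac{5\kappa_j}{4800}\ge5,
\]
which proves the lemma.
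\end{proof}

\section{Proof of the main result}

It remains to assemble the preceding lemmas.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Pass to a subsequence along which $\theta_n$ is bounded away from zero. Taking $\vp=g$ in Definition \ref{def:limit}, we see that every datum at which the Navier-Stokes limit holds belongs to the set $\mathcal G$ of this subsequence. Now apply Lemma \ref{lem:null}.

(ii) The limit holds on a set of positive measure in $\operatorname{span}\{f,g\}$. Hence $\theta_n\to0$ by (i), and the claim follows from \eqref{eq:theta} with $d=2$.

(iii) This is Lemma \ref{lem:barrier}.

(iv) This is Lemma \ref{lem:general}.
\end{proof}

\section{Appendix: Some auxiliary results}

In Section 3 we used the entropy inequality, see \cite[Appendix 1]{KL}. If $H(\lambda)<\infty$, $G$ is measurable and $e^{G}\in L^1(\mu)$, then
\begin{equation}\label{eq:entropy}
\int G\ud\lambda\le H(\lambda)+\log\int e^G\ud\mu .
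\end{equation}

The next lemma is needed in Section 7.

\begin{lem}
Let $\lambda^+,\lambda^-$ be probability measures with finite entropy, and let $\bar\lambda=\frac12(\lambda^++\lambda^-)$. Write $\ud\lambda^\pm=(1\pm h)\ud\bar\lambda$, and define their Jensen-Shannon divergence by
\[
I:=\frac12\int\big[(1+h)\log(1+h)+(1-h)\log(1-h)\big]\ud\bar\lambda .
\]
Then $I$ is unchanged if the same bimeasurable bijection is applied to both measures. Moreover,
\begin{equation}\label{eq:JS1}
I=\tfrac12H(\lambda^+)+\tfrac12H(\lambda^-)-H(\bar\lambda),
\end{equation}
and for every $G\in L^2(\bar\lambda)$,
\begin{equation}\label{eq:JS2}
\Big|\int G\ud\lambda^+-\int G\ud\lambda^-\Big|\le\Big(8I\int G^2\ud\bar\lambda\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
The invariance is clear from the definition. For \eqref{eq:JS1}, integrate the identity
\[
\log\frac{\ud\lambda^\pm}{\ud\mu}=\log(1\pm h)+\log\frac{\ud\bar\lambda}{\ud\mu}
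\]
with respect to $\lambda^\pm$, and take the average over the two signs. The left hand side of \eqref{eq:JS2} equals $2|\int Gh\ud\bar\lambda|$. For $|h|\le1$ we have $(1+h)\log(1+h)+(1-h)\log(1-h)\ge h^2$, so $\int h^2\ud\bar\lambda\le2I$. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

The last lemma is classical. It is used in Sections 5--7, and we recall the short argument.

\begin{lem}\label{lem:analytic}
Let $d=2$. The map $u_0\mapsto(S_tu_0)_{0\le t\le T}$ is continuous from $\D$ to $C([0,T];H^2)$. The function $\Phi$ is real analytic on every finite dimensional subspace of $\D$.
\end{lem}

\begin{proof}
Let $\mathbb P$ be the Leray projection. The mild form of \eqref{eq:NS} is $u=e^{t\Delta}u_0+\mathcal B(u,u)$, where
\[
\mathcal B(u,w)(t)=-\int_0^te^{(t-t')\Delta}\,\mathbb P\,\nabla\cdot(u\otimes w)(t')\ud t' .
\]
The space $H^2$ is an algebra, and $e^{t\Delta}\nabla$ has norm at most $Ct^{-1/2}$ on it. Hence the bilinear map $\mathcal B$ has norm at most $C\sqrt{t_0}$ on the complex space $C([0,t_0];H^2)$. Given $R>0$, take $t_0\le cR^{-2}$ with $c$ small. The Picard iterates are polynomials in $u_0$, and they converge uniformly on the complex ball $\{\|u_0\|_{H^2}<R\}$. So the local solution depends holomorphically on $u_0$ in this ball.

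For a real $u_0\in\D$, the solution is bounded in $H^2$ on $[0,T]$, see \cite{Temam}. Choose $R$ larger than this bound. In a neighbourhood of $u_0$, the solution on $[0,T]$ is then obtained by composing finitely many of the local solution maps. Both assertions follow.
\end{proof}

\end{document}
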